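\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathrsfs}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\id}{\operatorname{id}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Diff}{\operatorname{Diff}_0^\infty}
\newcommand{\Minv}{\mathcal M}
\newcommand{\He}{\mathscr H_{\mathrm e}}
\newcommand{\Sx}{\mathscr S}
\newcommand{\ee}{\mathfrak e}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}

\title[Classification of entropy functions]
{Classifying the Entropy Functions of Smooth Diffeomorphisms and Flows
on Closed Manifolds of Dimension at Least Four}
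\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed connected smooth manifold of dimension $d\geq4$. We
determine the simplices of all invariant measures, together with their entropy
functions, of the $C^\infty$ flows on $M$ and of the $C^\infty$
diffeomorphisms of $M$ isotopic to the identity. In both classes, every
nonnegative affine upper semicontinuous function on a metrizable Choquet
simplex occurs, subject to one condition: the function must have a zero if
$\chi(M)\neq0$. In particular, every such $M$ with $\chi(M)=0$ carries uniquely
ergodic diffeomorphisms and flows of any finite entropy. For flows the bound on
the dimension is optimal. For diffeomorphisms of three-manifolds we realize
every such function that has a zero, and every other one up to a single
additional Dirac measure. This removes the uncountably many extra ergodic
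measures from a realization theorem of Lin and Tian.
\end{abstract}

\maketitle

\section{Introduction}

Which families of invariant measures, with which entropies, can a smooth system
on a given closed manifold have? For a homeomorphism or a flow $T$ of a compact
metric space, let $\Minv(T)$ be the set of invariant Borel probabilities with
the weak$^*$ topology, and let $\He(T)$ be the set of entropies of the ergodic
ones. Entropy for a flow means entropy for its time-one map. Given a compact
convex set $\Sx$ and a function $\ee$ on it, we say that $T$ \emph{realizes}
$(\Sx,\ee)$ if there is an affine homeomorphism $\Phi:\Sx\to\Minv(T)$ with
\[
 h_{\Phi(p)}(T)=\ee(p)\qquad(p\in\Sx).
\]
We stress that $\Phi$ must be onto all of $\Minv(T)$. We call $(\Sx,\ee)$ an
\emph{entropy pair} if $\Sx$ is a nonempty compact metrizable Choquet simplex
and $\ee:\Sx\to[0,\infty)$ is affine and upper semicontinuous.

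Two restrictions are classical. By Newhouse's theorem \cite{Newhouse}, a
$C^\infty$ system on a closed manifold $M$ realizes only entropy pairs. If the
Euler characteristic $\chi(M)$ is nonzero, then every flow and every
diffeomorphism isotopic to the identity has a fixed point, so $\ee$ has a zero.
Low dimensions impose more. Positive entropy forces infinitely many periodic
orbits for smooth surface diffeomorphisms \cite{Katok} and for smooth
nonsingular flows in dimension three \cite{LimaSarig}.

In the opposite direction, Downarowicz and Serafin \cite{DS} realized every
entropy pair by a Toeplitz subshift. Herman \cite{Herman} constructed a minimal
analytic diffeomorphism of positive entropy on a four-manifold, and B\'eguin,
Crovisier and Le Roux \cite{BCL} constructed strictly ergodic homeomorphisms of
manifolds with positive entropy.

The closest earlier result is due to Lin and Tian \cite[Theorem~1.1]{LT}. On
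every closed manifold of dimension at least three, they realize any entropy
pair by the restriction of a $C^\infty$ diffeomorphism to an isolated minimal
Cantor set, in such a way that the other ergodic measures are Dirac masses at
fixed points. This disproves Katok's intermediate-entropy conjecture. Their
diffeomorphisms are the identity on an open set. The prescribed simplex is
therefore only a proper face, accompanied by uncountably many ergodic measures
of zero entropy.

We show that from dimension four on, the two classical restrictions are the
only ones. Throughout, $\Diff(M)$ denotes the group of $C^\infty$
diffeomorphisms of $M$ that are smoothly isotopic to the identity.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected smooth manifold of dimension $d\geq4$. For a
compact convex set $\Sx$ and a function $\ee$ on $\Sx$, the following are
equivalent.
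\begin{enumerate}[label=\textup{(\roman*)}]
\item Some $f\in\Diff(M)$ realizes $(\Sx,\ee)$.
\item Some $C^\infty$ flow on $M$ realizes $(\Sx,\ee)$.
\item $(\Sx,\ee)$ is an entropy pair, and $\chi(M)=0$ or $\ee$ has a zero.
\end{enumerate}
If $\chi(M)=0$, one can choose $f$ so that a single minimal Cantor set carries
all its invariant probabilities, and one can choose the flow without singular
points or closed orbits.
\end{theorem}

The next theorem also holds in dimension three.

\begin{theorem}\label{thm:fixed}
Let $M$ be a closed connected smooth manifold of dimension $d\geq3$, and let
$(\Sx,\ee)$ be an entropy pair.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\ee$ has a zero, then $(\Sx,\ee)$ is realized by some $f\in\Diff(M)$
with exactly one periodic point. Any prescribed extreme point at which $\ee$
vanishes can be made to correspond to the Dirac mass at that point.
\item In all cases there are $f\in\Diff(M)$, a fixed point $p$ and a minimal
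Cantor set $K$ such that $f|_K$ realizes $(\Sx,\ee)$ and $\delta_p$ is the only
ergodic measure not carried by $K$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:spectra}
Let $M$ be closed and connected of dimension at least four. A nonempty compact
set $A\subset[0,\infty)$ equals $\He(f)$ for some $f\in\Diff(M)$ if and only if
$\chi(M)=0$ or $0\in A$. If $\chi(M)=0$, then for every $H\geq0$ the manifold
$M$ carries a uniquely ergodic $C^\infty$ diffeomorphism and a uniquely ergodic
$C^\infty$ flow, both of topological entropy $H$.
\end{corollary}

\begin{remark}
For flows, Theorem~\ref{thm:main} fails on every closed three-manifold. Indeed,
a uniquely ergodic flow of positive entropy would be nonsingular and would have
no closed orbit, contrary to \cite{LimaSarig}. For diffeomorphisms,
Theorem~\ref{thm:fixed} fails on surfaces by \cite{Katok}.

We leave one case unsettled: diffeomorphisms of three-manifolds with $\ee>0$
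everywhere. There Theorem~\ref{thm:fixed}(ii) falls short of a full realization
by one Dirac measure. Also, our maps cannot be supported in a small solid torus
as those of \cite{LT} are, and we do not address the isolation and
approximation statements of that paper.
\end{remark}

\medskip
\noindent\textbf{Proof strategy and organization.}
We take from \cite{LT} the idea of placing a Downarowicz--Serafin subshift in a
horseshoe and destroying the rest of the horseshoe by a drift along a Lyapunov
function $L$. The extra measures in \cite{LT} sit where this drift stops. We
use instead a function that is defined only off a closed invariant set and has
no critical points at all. It is obtained by pushing critical points into that
set, in the way one classically pushes them to infinity in an open manifold.

For Theorem~\ref{thm:fixed}, we recode the subshift so that a zero-entropy
measure becomes a fixed point. We make this point a degenerate corner of a
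horseshoe and push all critical points into it.

For $\chi(M)=0$, we first find a function whose critical set consists of
parallel circles in one solid torus, on which the function is rotation
invariant. This refines the round handle decompositions of Asimov
\cite{Asimov}. Next we recode the subshift so that it equals its own time
reversal. We then form a mirror-symmetric plug in the manner of Wilson
\cite{Wilson} and Schweitzer \cite{Schweitzer}, and use the reversal to glue
its two copies of the subshift into one. The result is a flow whose closed
orbits, of unbounded periods as in Sullivan's example \cite{Sullivan}, fiber
the complement of a compact set. The critical circles are pushed along this
fibration into that set.

Section~\ref{sec:prelim} contains the symbolic and differential-topological
tools. Section~\ref{sec:fixed} proves Theorem~\ref{thm:fixed}, and
Section~\ref{sec:free} proves Theorem~\ref{thm:main} and
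Corollary~\ref{cor:spectra}.

\section{Preliminaries}\label{sec:prelim}

Subshifts are two-sided and have finite alphabets, and $\sigma$ is the left
shift. The flow of a vector field $W$ is written $\varphi_W^t$. The suspension
flow with constant roof $1$ over a subshift, which we call the \emph{unit
suspension}, realizes the same pair as the subshift.

\subsection{Toeplitz realizations and block frequencies}

\begin{lemma}[{\cite[Theorem~1 and pp.~222--223]{DS}}]\label{lem:DS}
Every entropy pair is realized by a minimal Toeplitz subshift $Y$ that has an
infinite odometer as a factor.
\end{lemma}

By the ergodic decomposition of entropy, it follows that if $\ee$ has a zero,
then it vanishes at an extreme point.

A \emph{block structure} on a subshift $X\subset\mathcal A^\Z$ consists of
strictly increasing integers $\ell_0\mid\ell_1\mid\cdots$ and continuous maps
$\pi_j:X\to\Z/\ell_j\Z$ with $\pi_j\circ\sigma=\pi_j+1$ and
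$\pi_{j+1}\equiv\pi_j\pmod{\ell_j}$. A \emph{$j$-interval} of $x$ is an integer
interval $[n,n+\ell_j)$ with $\pi_j(\sigma^nx)=0$. Having fixed
$\varepsilon\in\{0,1\}$, we call $x_{n+\varepsilon}\cdots x_{n+\ell_j-1}$ the
\emph{$j$-block} on this interval.

A $(j+1)$-block $w$ contains $m_j=\ell_{j+1}/\ell_j$ $j$-blocks at fixed
positions. Let $N_j(w,v)$ be the proportion of them equal to $v$. For
$\mu\in\Minv(\sigma|_X)$, let $\mu_j$ be the law of the $j$-block whose
interval contains the origin, and let $H(\mu_j)$ be its Shannon entropy. The
following description is standard.

\begin{lemma}\label{lem:blocks}
The map $\mu\mapsto(\mu_j)_j$ is an affine homeomorphism onto the set of
sequences of probability vectors with $\mu_j=\mu_{j+1}N_j$ for all $j$.
Moreover, $h_\mu(\sigma)=\lim_jH(\mu_j)/\ell_j$.
\end{lemma}

\begin{proof}
The map is continuous and affine. It is injective because $\mu_j$ determines
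the measure of each cylinder of length $n$ up to $O(n/\ell_j)$. Given a
consistent sequence $(\nu_j)$, choose for each $J$-block $w$ a point $x_w$ that
reads $w$ on the $J$-interval $[0,\ell_J)$. As $J\to\infty$, any limit point of
\[
 \sum_w\nu_J(w)\,\ell_J^{-1}\sum_{0\leq i<\ell_J}\delta_{\sigma^ix_w}
\]
is an invariant measure with the vectors $\nu_j$.

The entropy of $\sigma^{\ell_j}$ on $\{\pi_j=0\}$ is $\ell_jh_\mu(\sigma)$, so
$\ell_jh_\mu(\sigma)\leq H(\mu_j)+\log|\mathcal A|$. For the other inequality,
let $H_n$ be the entropy of the $\mu$-law of words of length $n$. Cut
$[0,\ell_j)$ into intervals of length $n$ with each of the $n$ possible offsets
and add the resulting bounds. This gives
$nH(\mu_j)\leq\ell_jH_n+n^2\log|\mathcal A|$. Let $j\to\infty$ and then
$n\to\infty$.
\end{proof}

The odometer gives the subshift $Y\subset\mathcal A^\Z$ of Lemma~\ref{lem:DS} a
block structure with $\varepsilon=0$. We denote its lengths by
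$1=q_0\mid q_1\mid\cdots$ and its set of $j$-blocks by $\mathcal B_j$. We may
pass to subsequences of $(q_j)_{j\geq1}$.

\subsection{Reversible realizations}

Suppose that an alphabet carries an involution $a\mapsto\bar a$ without fixed
points. For a word $w=a_1\cdots a_n$, put $\bar w=\bar a_n\cdots\bar a_1$. For a
sequence $y$, define $\bar y$ by $(\bar y)_n=\overline{y_{-n}}$.

\begin{lemma}\label{lem:reversible}
Every entropy pair is realized by an infinite minimal subshift $Z$, over an
alphabet with such an involution, which is invariant under $y\mapsto\bar y$ and
contains no word $a\bar a$.
\end{lemma}

\begin{proof}
Let $Y$ realize $(\Sx,2\ee)$ as in Lemma~\ref{lem:DS}. Pass to a subsequence so
that $m_j=q_{j+1}/q_j\geq\max\{5,j|\mathcal B_j|\}$. By minimality we may also
assume that every $(j+1)$-block contains every $j$-block at least twice. The
new alphabet consists of the \emph{letters} $a,\bar a$ with $a\in\mathcal A$
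and four \emph{separators} $0,1,\bar0,\bar1$.

Put $c_0(a)=a$. For $u=u_1\cdots u_m\in\mathcal B_{j+1}$, where $m=m_j$ and
$u_i\in\mathcal B_j$, put
\[
 c_{j+1}(u)=w_1s_1w_2s_2\cdots s_{m-1}w_m,\qquad
 (s_1,\dots,s_{m-1})=(0,1,1,0,\dots,0).
\]
Here $w_i=c_j(u_i)$ if $u_i$ is an odd-numbered occurrence of that block in the
list $u_1,\dots,u_m$, and $w_i=\overline{c_j(u_i)}$ otherwise. Let
\[
 \mathcal W_j=\{c_j(u),\overline{c_j(u)}:u\in\mathcal B_j\}.
\]
By induction, these are $2|\mathcal B_j|$ distinct words of length $2q_j-1$.

Let $Z$ consist of the sequences all of whose subwords occur in words of
$\bigcup_j\mathcal W_j$. It is invariant under reversal. Letters and separators
alternate, so $a\bar a$ never occurs. Every word of $\mathcal W_j$ occurs in
every word of $\mathcal W_{j+1}$, so $Z$ is minimal.

For $J>j$, a word of $\mathcal W_J$ is a concatenation of words of
$\mathcal W_j$ with single separators between them, which we call $j$-gaps. The
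$0$-gaps are exactly the separators. The $j$-gaps inside one word of
$\mathcal W_{j+1}$ read $0110\cdots0$ or
$\bar0\cdots\bar0\bar1\bar1\bar0$. Both strings begin and end with a zero.
Hence two consecutive $j$-gaps read $11$ or $\bar1\bar1$ only in the displayed
positions, and such a pair locates the $(j+1)$-gaps. By induction, the
positions of the $j$-gaps can be read from a window of bounded length. Thus $Z$
has a block structure with $\ell_j=2q_j$ and $\varepsilon=1$, whose set of
$j$-blocks is $\mathcal W_j$. In particular, $Z$ is infinite.

Let $(\nu_j)$ be a consistent sequence for $Z$, and put
\[
 \alpha_j=\sum_{w\in\mathcal W_j}|\nu_j(w)-\nu_j(\bar w)|.
\]
The alternation rule gives $|N_j(w,v)-N_j(w,\bar v)|\leq1/m_j$. Hence
$\alpha_j\leq2|\mathcal B_j|/m_j\to0$. On the other hand,
$N_j(\bar w,\bar v)=N_j(w,v)$ gives $\alpha_j\leq\alpha_{j+1}$. So every
$\alpha_j$ is zero. Consequently, the formula
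\[
 \nu_j(c_j(u))=\nu_j\bigl(\overline{c_j(u)}\bigr)=\tfrac12\mu_j(u)
\]
is an affine homeomorphism between the consistent sequences for $Y$ and those
for $Z$. Since $H(\nu_j)=H(\mu_j)+\log2$, Lemma~\ref{lem:blocks} shows that it
halves entropy.
\end{proof}

\subsection{Realizations with a fixed point}

The next recoding uses the familiar fact that the typical blocks of a
zero-entropy measure can be compressed at an arbitrarily small rate.

\begin{lemma}\label{lem:fixedshift}
Let $(\Sx,\ee)$ be an entropy pair, and let $p_0$ be an extreme point with
$\ee(p_0)=0$. The pair is realized by a subshift $Z$ whose only periodic point
is $0^\infty$, in such a way that $p_0$ corresponds to $\delta_{0^\infty}$.
\end{lemma}

\begin{proof}
Let $Y$ be given by Lemma~\ref{lem:DS}, and let $\mu^0$ be the ergodic measure
corresponding to $p_0$. We choose a subsequence of lengths, with
$q_j\geq2^{j+3}$ for $j\geq1$, and sets $\mathcal G_j\subset\mathcal B_j$ such
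that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\mu^0_j(\mathcal G_j)>1-2^{-j}$;
\item in each $u\in\mathcal G_j$, every word of length at most $j$ has
frequency within $1/j$ of its $\mu^0$-measure;
\item for $j\geq2$ and $u\in\mathcal G_j$, more than a proportion $1-2^{1-j}$
of the $(j-1)$-blocks of $u$ lie in $\mathcal G_{j-1}$;
\item $\log_2|\mathcal G_j|\leq2^{-j-1}q_j$.
\end{enumerate}
Suppose that the lower levels have been chosen, and take $q_j$ large. By the
ergodic theorem, a $\mu^0_j$-random block satisfies (b) and (c) with
probability close to $1$. The ratio $H(\mu^0_j)/q_j$ is close to $0$. So by
Markov's inequality, the block also satisfies
$-\log_2\mu^0_j(u)\leq2^{-j-1}q_j$ with probability close to $1$. Let
$\mathcal G_j$ consist of the blocks with these three properties.

Add four new symbols $0,1,\langle,\rangle$ to $\mathcal A$. By (d), we can
assign to the blocks $u\in\mathcal G_j$ distinct words $\kappa(u)$ of length
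$q_j$ of the following form. The first symbol is $\langle$, the last is
$\rangle$, and the others are $0$ or $1$, with $1$ allowed only at positions
divisible by $2^j$. At most a proportion $2^{1-j}$ of the symbols of
$\kappa(u)$ are nonzero.

Call a $j$-interval of $y\in Y$ \emph{special} if its block $u$ lies in
$\mathcal G_j$. Put $\Psi_0(y)=y$. Obtain $\Psi_j(y)$ from $\Psi_{j-1}(y)$ by
overwriting each special $j$-interval with $\kappa(u)$. Each $\Psi_j$ is
continuous and commutes with $\sigma$. For $j\geq1$, the sequences
$\Psi_{j+1}(y)$ and $\Psi_j(y)$ differ only on special $(j+1)$-intervals. By
(c), they differ there on a proportion at most
$2^{-j}+2^{1-j}+2^{-j}=2^{2-j}$ of the positions. Therefore
$\Psi=\lim_j\Psi_j$ exists almost everywhere for every invariant $\mu$, and
$(\Psi_j)_*\mu\to\Psi_*\mu$ uniformly in $\mu$. So $\Psi_*$ is continuous and
affine. By (a), $\Psi_*\mu^0=\delta_{0^\infty}$.

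Let $Y_*$ be the invariant Borel set of those $y$ for which every integer lies
in only finitely many special intervals. By (b) and the ergodic theorem, $Y_*$
has full measure for each ergodic $\mu\neq\mu^0$. On $Y_*$, the map $\Psi$
overwrites the maximal special intervals. The brackets locate these intervals,
so $\Psi$ is injective on $Y_*$ and omits the value $0^\infty$. Every invariant
measure has the form $t\mu^0+(1-t)\mu'$ with $\mu'(Y_*)=1$. Hence $\Psi_*$ is
injective and preserves entropy.

Let $Z$ be the closure of $\Psi(Y_*)\cup\{0^\infty\}$. It remains to show that
every ergodic measure $\nu\neq\delta_{0^\infty}$ on $Z$ is carried by
$\Psi(Y_*)$. Let $z=\lim_n\Psi(y^n)$, where $y^n\in Y_*$ and $y^n\to y$.
Suppose that for each integer $i$, the levels of the special intervals of the
$y^n$ containing $i$ are bounded. Then $y\in Y_*$ and $z=\Psi(y)$. Otherwise,
along a subsequence, special intervals whose levels tend to infinity exhaust a
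half-line. On this half-line, $z$ has at most one $1$ and at most one bracket,
and is $0$ elsewhere. By the ergodic theorem, such sequences form a $\nu$-null
set.

Thus $\Psi_*$ maps $\Minv(\sigma|_Y)$ onto $\Minv(\sigma|_Z)$. Since $Y$ has no
periodic point, $Z$ has none other than $0^\infty$.
\end{proof}

\subsection{Lyapunov functions}

\begin{lemma}\label{lem:lyapunov}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $E$ be a closed subset of a closed manifold $M$, and let $L$ be a
smooth function on $M\setminus E$ without critical points. Then some smooth
vector field $V$ on $M$ vanishes on $E$ and satisfies $dL(V)>0$ on
$M\setminus E$.
\item Let $O$ be an invariant Borel set of a homeomorphism $T$, and let
$L:O\to\R$ be a Borel function with $L\circ T>L$. Then $\mu(O)=0$ for every
invariant probability $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take a partition of unity $(\psi_i)$ on $M\setminus E$ with compact
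supports. Put $V=\sum_ic_i\psi_i\nabla L$, where the $c_i>0$ decrease fast
enough for the series to converge in $C^\infty$. For (ii), the positive
function $\arctan L\circ T-\arctan L$ has integral zero over $O$.
\end{proof}

\subsection{Removing rays and extending rotations}

\begin{lemma}\label{lem:ray}
Let $\Gamma$ be a properly embedded copy of $[0,\infty)$ in an $n$-manifold $N$
without boundary, where $n\geq2$. There is a diffeomorphism
$J:N\to N\setminus\Gamma$ equal to the identity outside an arbitrarily thin
tube about $\Gamma$. If $\Gamma$ is part of a curve of fixed points of a circle
action defined near it, then the tube can be chosen invariant and $J$
equivariant on the tube.
\end{lemma}

\begin{proof}
Choose a tube $D^{n-1}\times[-1,\infty)$, closed in $N$, in which
$\Gamma=\{0\}\times[0,\infty)$. In the equivariant case, choose it so that the
circle acts by rotations of $D^{n-1}$. Let $\psi\geq0$ be a radial bump
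function that is supported near $(0,0)$ and equals $1$ there. The map
\[
 (y,s)\longmapsto\Bigl(y,\ s+\int_{-1}^s\frac{\psi(y,t)}{|y|^2+t^2}\,dt\Bigr)
\]
is a diffeomorphism from the complement of $\Gamma$ in the tube onto the tube.
It is the identity near the boundary and commutes with rotations of $y$. Let
$J$ be its inverse, extended by the identity.
\end{proof}

Let $L$ be a smooth function on a manifold of dimension $d\geq4$. A
\emph{rotation chart} for $L$ is a chart with coordinates
$(y,z)\in\R^{d-2}\times\C$ such that both its image and $L$ are invariant under
the rotations $(y,z)\mapsto(y,e^{it}z)$. Its \emph{axis} is $\{z=0\}$. By the
Morse lemma, every nondegenerate critical point lies on the axis of a rotation
chart.

\begin{lemma}\label{lem:rotation}
Let $\alpha$ be a compact embedded arc with disjoint compact subarcs
$\alpha_1,\dots,\alpha_n$. Suppose that each $\alpha_i$ has a neighborhood in
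$\alpha$ lying in the axis of a given rotation chart. Suppose also that outside
the $\alpha_i$, the arc contains no critical point of $L$ and only finitely
many critical points of $L|_\alpha$.

Then some neighborhood of $\alpha$ carries a circle action that preserves $L$
and agrees with the given rotation near each $\alpha_i$. This action is free
outside a fixed submanifold of codimension two that contains $\alpha$.
\end{lemma}

\begin{proof}
We first find a smooth $\C$-valued function $z$ near $\alpha$ that vanishes on
$\alpha$ and equals the given coordinate near each $\alpha_i$. We require that
$(L,z)$ be a submersion at the points of $\alpha$ outside the $\alpha_i$. It is
enough to prescribe $dz$ along $\alpha$, as an independent pair of covectors
conormal to $\alpha$. The conormal space has dimension $d-1\geq3$, so the space
of such pairs is connected, and we can interpolate between the given ones.
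Independence from $dL$ is automatic except at the finitely many critical points
of $L|_\alpha$. There it is achieved by a small perturbation.

Near $\alpha$, the set $A=\{z=0\}$ is a submanifold of codimension two, and
$L|_A$ has no critical point on $\alpha$ outside the $\alpha_i$. Choose a
smooth retraction $r_0$ onto $A$ that equals $(y,z)\mapsto(y,0)$ near each
$\alpha_i$. Choose a vector field $U$ on $A$ with $dL(U)=1$ outside very small
neighborhoods of the $\alpha_i$. Near $\alpha$, put
\[
 r(x)=\varphi_U^{\,L(x)-L(r_0(x))}(r_0(x)).
\]
This is again a retraction onto $A$. It is invariant under the given rotation
near each $\alpha_i$, and it satisfies $L\circ r=L$ elsewhere. The map $(r,z)$
embeds a neighborhood of $\alpha$ in $A\times\C$. Rotating the second
coordinate gives the action.
\end{proof}

\section{The construction with one fixed point}\label{sec:fixed}

We need a horseshoe whose fixed point is the vertex of a sector outside which
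nothing moves. Put
\[
 C=\{(u,v)\in\R^2:|u-v|\leq2(u+v)\}.
\]

\begin{lemma}\label{lem:horseshoe}
For every $k\geq1$ there are a compactly supported smooth isotopy
$(G_s)_{0\leq s\leq1}$ of $\R^2$ and a topological embedding
$\iota:\{0,\dots,k\}^\Z\to\{0\}\cup\inte C$ such that $G_0=\id$, every $G_s$ is
the identity outside $\inte C$, and
\[
 \iota(0^\infty)=0,\qquad G_1\circ\iota=\iota\circ\sigma.
\]
\end{lemma}

\begin{proof}
Let $\xi$ be a bounded smooth function on $\R$ with $\xi=0$ on $(-\infty,0]$
and $\xi'>0$ on $(0,\infty)$. Let $g_0$ be the time-one map of
$-\xi\partial_t$. It fixes $0$, and $0<g_0'<1$ on $(0,\infty)$. Choose
increasing affine maps $g_1,\dots,g_k$ of $[0,1]$ onto disjoint subintervals of
$(g_0(1),1)$.

Every $g_i$ strictly decreases distances in $[0,1]$. By compactness, the
lengths of the intervals $g_{i_1}\cdots g_{i_n}([0,1])$ tend to zero uniformly
as $n\to\infty$. Hence
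\[
 \iota(y)=\Bigl(\lim_ng_{y_0}\cdots g_{y_n}(0),\
                \lim_ng_{y_{-1}}\cdots g_{y_{-n}}(0)\Bigr)
\]
is an embedding. It conjugates $\sigma$ to the map given by
\begin{equation}\label{eq:branches}
 (u,v)\longmapsto(g_i^{-1}(u),g_i(v))
 \quad\text{on }R_i=g_i([0,1])\times[0,1].
\end{equation}

The field $\xi(u)\partial_u-\xi(v)\partial_v$ vanishes to infinite order at the
origin. Multiply it by a cutoff on $\R^2\setminus\{0\}$ that has bounded
support in $\inte C$, equals $1$ on $[0,1]^2\setminus\{0\}$, and is homogeneous
of degree zero near the origin. The product is smooth on $\R^2$. Its flow
$G'_s$ satisfies \eqref{eq:branches} on $R_0$ at time one.

The open set $O=\inte C\setminus G'_1(R_0)$ is connected. Both $G'_1$ and
\eqref{eq:branches} embed $R_1\sqcup\dots\sqcup R_k$ in $O$, preserving
orientation. By the disk theorem \cite{Palais}, an isotopy $G''_s$ starting at
the identity and compactly supported in $O$ carries the first embedding to the
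second. Put $G_s=G''_s\circ G'_s$.
\end{proof}

\begin{proposition}\label{prop:fixed}
Let $M$ be closed and connected of dimension $d$, and let
$Z\subset\{0,\dots,k\}^\Z$ be a subshift containing $0^\infty$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $d\geq3$, some $f\in\Diff(M)$ has a compact invariant set $K$ that
carries all its invariant probabilities and on which $f$ is conjugate to
$\sigma|_Z$.
\item If $d\geq4$, some $C^\infty$ flow on $M$ realizes the same pair as $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Identify an open subset of $M$ with $\R^d$, and call the origin $p$.

(i) Write points of $\R^d$ as $(u,v,w)$ with $w\in\R^{d-2}$. Let
$\beta:\R^{d-2}\to[0,1]$ be smooth and compactly supported, with $\beta(0)=1$.
The formula
\[
 F(u,v,w)=(G_{\beta(w)}(u,v),w),
\]
extended by the identity, defines $F\in\Diff(M)$. On
$K=\iota(Z)\times\{0\}$, the map $F$ is conjugate to $\sigma|_Z$. Let $D$ be a
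large closed ball centered at $p$. Then $F$ is the identity outside
$P=D\cap(C\times\R^{d-2})$.

Choose a Morse function $L_0$ on $M$ that equals $w_1$ near $D$. The set
$M\setminus P$ is connected, and it contains the half-line $\{u=v<0,\ w=0\}$.
So there is a ray $\Gamma\subset M\setminus P$, properly embedded in
$M\setminus\{p\}$, that passes through all critical points of $L_0$ and tends
to $p$ along this half-line. Apply Lemma~\ref{lem:ray} in $M\setminus\{p\}$
with a tube that misses $P$.

The function $L=L_0\circ J$ on $M\setminus\{p\}$ has no critical points. It
equals $w_1$ on $P\setminus\{p\}$, so $L\circ F=L$. Take $V$ from
Lemma~\ref{lem:lyapunov}(i) with $E=K$, and put
\[
 f=\varphi_V^1\circ F.
\]
Then $f=F$ on $K$, and $L\circ f>L$ on $M\setminus K$.
Lemma~\ref{lem:lyapunov}(ii) completes the proof of (i).

(ii) Now write points of $\R^d$ as $(z,x,w)\in\C\times\R\times\R^{d-3}$, and
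take $\beta$ as before, but on $\R^{d-3}$. Where $z\neq0$, use coordinates
$(u,v,s,w)$ defined by
\[
 u+v=|z|,\qquad u-v=x,\qquad s=\frac{\arg z}{2\pi}\in\R/\Z.
\]
Reparametrize $(G_s)$ so that it is stationary near $s=0$ and $s=1$. It is then
generated by planar vector fields $U_s$ that depend smoothly on $s\in\R/\Z$.
These vanish for $u+v\leq0$, hence to infinite order along $u+v=0$. So
$\beta(w)U_s$ extends by zero to a smooth field on $\R^d$. For a large closed
ball $D$ centered at $p$, it is supported in $\inte D$ and in
$P=D\cap\{|x|\leq2|z|\}$. The field $\partial_s$ is a linear rotation field, so
it is smooth as well.

The flow of $\partial_s+\beta(w)U_s$ preserves the compact set $\widehat K$
swept out by $\iota(Z)$ in $\{w=0\}$, and we may assume that
$\widehat K\subset\inte D$. This set is obtained from the unit suspension of
$Z$ by collapsing the closed orbit of $0^\infty$ to $p$. The collapse induces
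an affine homeomorphism on invariant measures and preserves entropy. Let $\eta$
be a cutoff supported in $\inte D$ and equal to $1$ near $\widehat K$. Put
\[
 W=\eta\,\partial_s+\beta(w)U_s.
\]

Again let $L_0$ be a Morse function equal to $w_1$ near $D$. Choose an embedded
arc $\alpha$ that ends at $p$ and meets $D$ exactly in the radius
$\{z=0,\ w=0,\ x\leq0\}$. Let it pass through each critical point of $L_0$
along the axis of a rotation chart, and put it in general position elsewhere.
Lemma~\ref{lem:rotation} gives a circle action near $\alpha$ that preserves
$L_0$ and rotates $z$ near $\alpha\cap D$.

Apply the equivariant form of Lemma~\ref{lem:ray} to the ray
$\alpha\setminus\{p\}$ in $M\setminus\{p\}$, with a thin tube that misses $P$.
Then $L=L_0\circ J$ has no critical points. It equals $w_1$ on
$P\setminus\{p\}$, and it is invariant under the rotation of $z$ on
$D\setminus\{p\}$. Hence $dL(W)=0$. Take $V$ from Lemma~\ref{lem:lyapunov}(i)
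with $E=\widehat K$. The flow of $W+V$ agrees with that of $W$ on $\widehat K$
and strictly increases $L$ elsewhere. So $\widehat K$ carries all its invariant
probabilities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
For (i), apply Proposition~\ref{prop:fixed}(i) to the subshift of
Lemma~\ref{lem:fixedshift}. Every periodic orbit carries an invariant measure,
so it lies in $K$, and hence it is the fixed point. For (ii), apply the same
proposition to $Y\cup\{0^\infty\}$, where $Y$ is given by Lemma~\ref{lem:DS}
and $0$ is a new symbol.
\end{proof}

\section{The construction without fixed points}\label{sec:free}

In this section $d\geq4$. We first gather the critical points of a function
into one symmetric solid torus, and then build the flow that absorbs them.

\subsection{Functions with parallel critical circles}

Call a circle of critical points of $L$ \emph{spanned} if it bounds an embedded
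disk with the following properties. The disk lies in a rotation chart and is
invariant under the rotation. It meets the axis only at its center, and its
interior contains no critical point.

\begin{lemma}\label{lem:move}
Suppose that, in coordinates centered at $p$,
\[
 L=L(p)+Q(y)+\epsilon|z|^2,\qquad(y,z)\in\R^{d-2}\times\C,
\]
where $Q$ is a nondegenerate quadratic form and $\epsilon=\pm1$. One can change
$L$ in an arbitrarily small neighborhood of $p$, and not on the axis, so that
it becomes $L(p)+Q(y)-\epsilon|z|^2$ near $p$ and the only new critical points
form a nondegenerate spanned circle. The spanning disk can be taken in that
neighborhood and disjoint from a prescribed line through $p$ in the axis.
\end{lemma}

\begin{proof}
Choose a compactly supported smooth function $\beta$ on $[0,\infty)$ with
$\beta(s)=2s$ near $0$, such that $\beta'=1$ at exactly one point $s_0$ and
$\beta''(s_0)<0$. Let $\psi(y)$ be a cutoff with small support, equal to $1$
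near $0$. Replace $L$ by
\[
 L-\epsilon\,\delta\,\psi(y)\,\beta(|z|^2/\delta).
\]
For small $\delta>0$, the $y$-derivative vanishes only at $y=0$. There the
$z$-derivative vanishes exactly when $z=0$ or $|z|^2=\delta s_0$. Since
$d-2\geq2$, we can choose a small $y_0$ off the prescribed line. The required
disk is
\[
 \Bigl\{\Bigl(\bigl(1-\tfrac{|z|^2}{\delta s_0}\bigr)y_0,\ z\Bigr):
 |z|^2\leq\delta s_0\Bigr\}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:round}
Let $M$ be closed and connected, with $d\geq4$ and $\chi(M)=0$. There are an
open subset $B\times S^1\subset M$, where $B$ is an open $(d-1)$-ball, and a
smooth function $L_0$ on $M$ with no critical points outside this subset, such
that
\[
 L_0(b,t)=\lambda(b)\qquad((b,t)\in B\times S^1)
\]
for a function $\lambda$ with finitely many critical points.
\end{proposition}

\begin{proof}
\emph{Step 1: pairing the critical points.}
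Start with a Morse function $L$ that has one local minimum, one local maximum,
and distinct critical values ordered by index \cite[\S\S4 and~8]{Milnor}. Since
$\chi(M)=0$, there are equally many critical points of even and of odd index.
We split them into pairs $(p,q)$ with $L(p)<L(q)$ and indices of opposite
parity. If $d$ is even, any such pairing will do. If $d$ is odd, we need $p$ to
have even index in every pair, and we first add critical points as follows.

Let $n$ be the number of critical points other than the extrema. Choose $n$
disjoint boxes $D^{d-1}\times[a,b]$ along gradient lines from the minimum to
the maximum. On each box $L$ is the last coordinate, and $(a,b)$ contains all
critical values except the extreme ones. In each box create two critical
points, of indices $2$ and $3$, with increasing critical values in $(a,b)$
\cite[Lemma~8.2]{Milnor}.

Replacing $L(x,t)$ in a box by $g(L(x,g^{-1}(t)))$, for an increasing
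diffeomorphism $g$ of $[a,b]$, changes nothing near the boundary of the box and
moves the two critical values at will. Place the new points of index $2$ below
the $n$ old points, and those of index $3$ above them, keeping all critical
values distinct. Pair each of the $n$ old points with a new point of the
opposite parity. The even points that remain lie below the odd points that
remain, and there are equally many of each. Pair them in any way.

In both cases every point of index $1$ lies below every point of index $d-1$;
for odd $d$ this uses $d\geq5$. Passing upward through a point of index at most
$d-2$ keeps a level connected. So does passing downward through a point of
index at least $2$. Hence all regular levels are connected.

Now apply Lemma~\ref{lem:move} at the minimum and at the maximum. These two
points keep their values and the parity of their indices, and the extreme
values are now attained on two spanned circles. The new regular levels near
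these circles are copies of $S^1\times S^{d-2}$. Thus all regular levels remain
connected, and no isolated critical point is a local extremum.

\emph{Step 2: arcs.}
Any two regular points at different levels are joined by an arc along which $L$
has nonzero derivative. Indeed, one crosses each intermediate critical level
along a short regular gradient segment, and joins these segments using the
connectedness of the regular levels.

Let $(p,q)$ be a pair in which $p$ has even index. Choose Morse coordinates at
both points and an arc $\gamma$ that proceeds as follows. It passes through $p$
along a coordinate line on which $L$ has a minimum. It then rises to $q$, and
passes through $q$ along a coordinate line on which $L$ has a maximum. Finally
it descends to a level below $L(p)$. The function $\ell=L\circ\gamma$ has
exactly two critical points, at $p$ and $q$.

If $p$ has odd index, then $d$ is even and $q$ has even index for $-L$. In that
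case we do the same, here and in Step~3, with $-L$ and $(q,p)$ in place of $L$
and $(p,q)$.

Since $d\geq4$, general position makes the arcs embedded and pairwise disjoint.
It also makes each of them miss the spanning disks and the other critical
points.

\emph{Step 3: cancellation.}
The Hessians normal to $\gamma$ at $p$ and $q$ have the even indices
$\operatorname{ind}p$ and $\operatorname{ind}q-1$. Apply Lemma~\ref{lem:move}
repeatedly in negative normal planes, in smaller and smaller neighborhoods,
until both normal Hessians are positive definite. This leaves $\ell$ unchanged.
It creates spanned circles whose disks miss the arcs and the earlier disks.

Extend the Morse coordinates at $p$ and $q$ to tubular coordinates $(t,y)$
about $\gamma$, reflecting one normal coordinate at $q$ if necessary. Away from
$p$ and $q$, replace $t$ by the nearby solution $t'$ of $\ell(t')=L-|y|^2$.
Near $p$ and $q$ this equation already holds with $t'=t$. We may thus assume
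that
\[
 L=\ell(t)+|y|^2\qquad(|y|\leq r)
\]
on a thin tube that misses the other arcs and all the disks.

The function $\ell$ decreases near both ends of $\gamma$, and its final value
is below $L(p)$. So there is a smooth $\ell_1\leq\ell$ with $\ell_1'<0$ that
equals $\ell$ near both ends. Let $\omega$ be a nonincreasing smooth function
equal to $1$ near $0$ and to $0$ near $r^2$. As in the classical cancellation
argument (see \cite{Laudenbach}), replace $L$ on the tube by
\[
 L_1=\ell(t)+|y|^2+\omega(|y|^2)\bigl(\ell_1(t)-\ell(t)\bigr).
\]
Then $\partial_yL_1=2y\,(1+\omega'\cdot(\ell_1-\ell))$ is nonzero for $y\neq0$,
and $\partial_tL_1=\ell_1'<0$ for $y=0$. Thus $p$ and $q$ disappear, and no
critical point is created.

After all pairs have been treated, we have a function $L_0$ whose critical set
consists of finitely many spanned circles. Their disks $\Delta_i$ are pairwise
disjoint.

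\emph{Step 4: joining the circles.}
Choose an embedded arc $\alpha$ that passes through the center of each
$\Delta_i$ along the corresponding axis and is otherwise in general position.
Since $d\geq4$, it meets the disks only at their centers.
Lemma~\ref{lem:rotation} gives a circle action near $\alpha$ that preserves
$L_0$ and agrees with the given rotations near the centers. Together with the
rotations near the disks, it defines a circle action on a connected invariant
neighborhood of $\alpha\cup\bigcup_i\Delta_i$.

The fixed set of this action has codimension two. Its complement is therefore a
principal circle bundle over a connected $(d-1)$-manifold, and the critical
circles are fibers. Choose an open ball $B$ in the base that contains the
corresponding finite set. The bundle is trivial over $B$.
\end{proof}

\subsection{A reversible plug}

Let $Z$ be a subshift as in Lemma~\ref{lem:reversible}. Put
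\[
 \Sigma=(\R/2\Z)\times\R^{d-2},\qquad\rho(s,x')=(s+1,x').
\]

\begin{lemma}\label{lem:suspension}
There is a compactly supported smooth vector field $X$ on $\Sigma$ with
$\rho_*X=-X$, and a compact $\rho$-invariant set $\widehat K$ on which the flow
of $X$ is the unit suspension of $Z$.
\end{lemma}

\begin{proof}
It is enough to treat $\dim\Sigma=3$, since further coordinates can be added
with a cutoff. For each symbol $a$, choose an increasing affine map $g_a$ of
$[0,1]$ onto an interval $I_a\subset(0,1)$, with the $I_a$ pairwise disjoint.
For $y\in Z$, put
\[
 u(y)=\lim_ng_{y_1}\cdots g_{y_n}(0),\qquad v(y)=u(\bar y).
\]
The triple $(y_0,u(y),v(y))$ determines $y$. If $y_0y_1=ab$, then
$u(\sigma y)=g_b^{-1}(u(y))$ and $v(\sigma y)=g_{\bar a}(v(y))$.

Choose orientation-preserving embeddings
$e_a:[0,1]^2\times[-\frac14,\frac14]\to\Sigma$ with disjoint images such that
\[
 \rho\circ e_a(u,v,t)=e_{\bar a}(v,u,-t).
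\]
This is possible because $\rho$ and $a\mapsto\bar a$ have no fixed points, and
because $\rho$ and $(u,v,t)\mapsto(v,u,-t)$ both preserve orientation.

For each pair $(a,b)$ with $b\neq\bar a$, we join these boxes by an embedded
tube $e_{ab}:I_b\times[0,1]\times[0,1]\to\Sigma$ satisfying
\[
 e_{ab}(u,v,t)=
 \begin{cases}
  e_a(u,v,t),&t\leq\frac14,\\
  e_b(g_b^{-1}(u),g_{\bar a}(v),t-1),&t\geq\frac34.
 \end{cases}
\]
The involution $(a,b)\mapsto(\bar b,\bar a)$ fixes none of these pairs. For one
pair in each orbit, obtain the middle part of the tube by thickening an arc
that avoids the boxes. The two prescribed ends have compatible orientations. By
general position, the middle parts can be chosen so that their projections to
the three-manifold $\Sigma/\rho$ are embedded and disjoint. Define the
remaining tubes by
\[
 e_{\bar b\bar a}\bigl(g_{\bar a}(v),g_b^{-1}(u),1-t\bigr)
 =\rho\circ e_{ab}(u,v,t).
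\]
They have the prescribed ends as well.

The fields $\partial_t$ on the boxes and tubes fit together to a field that
$\rho$ reverses. The set
\[
 \widehat K=\{e_{y_0y_1}(u(y),v(y),t):y\in Z,\ 0\leq t\leq1\}
\]
lies in the interior of their union, and the flow on it is the unit suspension
of $Z$. It is $\rho$-invariant because $Z$ is invariant under reversal.
Multiply the field by a $\rho$-invariant cutoff that equals $1$ near
$\widehat K$.
\end{proof}

\begin{proposition}\label{prop:plug}
Let $B$ be an open $(d-1)$-ball and $S^1=\R/2\Z$. There are a smooth vector
field $W$ on $B\times S^1$, compact invariant sets $\widehat K\subset E$, a
nonempty compact set $K_0\subset B$, and a submersion
\[
 \Pi:(B\times S^1)\setminus E\longrightarrow B\setminus K_0
\]
with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Outside a compact set, $W$ generates the rotation of the second factor
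and $\Pi$ is the first projection.
\item The map $\Pi$ is constant along the orbits of $W$.
\item The flow on $\widehat K$ is the unit suspension of $Z$.
\item Some continuous function on $E\setminus\widehat K$ increases strictly
along orbits.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $X$ and $\widehat K$ from Lemma~\ref{lem:suspension}. Choose a smooth
$\rho$-invariant function $a_0:\Sigma\to[0,1]$ that has zero set $\widehat K$
and equals $1$ outside a compact set. On $\Sigma\times\R$, with coordinates
$(x,\theta)$, put
\[
 W=\cos(\pi\theta)\,X+
   \bigl(a_0(x)\cos^2(\pi\theta)+\sin^2(\pi\theta)\bigr)\partial_\theta.
\]
This field is preserved by $T(x,\theta)=(\rho x,\theta+1)$ and reversed by
$R(x,\theta)=(x,1-\theta)$. Its $\theta$-component is positive except on the
invariant set $\widehat K\times\Z$.

Let $x\notin\widehat K$. The orbit of $(x,0)$ enters $\{\theta>0\}$ and
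satisfies $\dot\theta\geq\sin^2(\pi\theta)$. It therefore reaches
$\{\theta=\frac12\}$, the fixed set of $R$, at a finite time $\tau$. Since $R$
reverses the flow, the orbit is at $R(x,0)=(x,1)$ at time $2\tau$. By
$T$-invariance, it passes through $(x,n)$ for every $n\in\Z$.

The map $(x,t)\mapsto\varphi_W^t(x,0)$ is an injective local diffeomorphism on
$(\Sigma\setminus\widehat K)\times\R$. Its image $\Omega$ is open and invariant
under both the flow and $T$. Sending $\varphi_W^t(x,0)$ to $x$ defines a
submersion $\widetilde\Pi:\Omega\to\Sigma\setminus\widehat K$. It is constant
along orbits, and $\widetilde\Pi\circ T=\rho\circ\widetilde\Pi$.

Pass to the quotient $N=(\Sigma\times\R)/T$. Put $E=N\setminus(\Omega/T)$ and
$K_0=\widehat K/\rho$, and identify $\widehat K$ with the image of
$\widehat K\times\{0\}$. Then $\widetilde\Pi$ descends to a submersion
\[
 \Pi:N\setminus E\longrightarrow(\Sigma/\rho)\setminus K_0.
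\]
For $x$ outside a compact set, the line $\{x\}\times\R$ is an orbit in $\Omega$
on which $W=\partial_\theta$. Hence $E$ is compact. On $\widehat K$ we have
$W=X$. The orbits in $E\setminus\widehat K$ never meet $\{\theta\in\Z\}$. So
$\theta\in(0,1)$ is a continuous function on that set, and it increases
strictly along orbits.

Finally, the formula
\[
 [s,x',\theta]\longmapsto\bigl((s\bmod1,\ x'),\ \theta+s\bmod2\bigr)
\]
is a diffeomorphism $N\to(\Sigma/\rho)\times S^1$. It takes $\partial_\theta$
to the rotation field, and it identifies $\Pi$ with the first projection
outside a compact set. Embed $\Sigma/\rho=(\R/\Z)\times\R^{d-2}$ as an open
subset of $B$. Extend $W$ by the rotation field and $\Pi$ by the first
projection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (i) or (ii). The invariant probabilities form a nonempty compact
metrizable Choquet simplex, on which entropy is finite and affine. Entropy is
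upper semicontinuous by \cite{Newhouse}, applied to the time-one map in case
(ii). If $\chi(M)\neq0$, the Lefschetz theorem or the Poincar\'e--Hopf theorem
gives an invariant Dirac measure, which has zero entropy. So (iii) holds.

Assume (iii). If $\chi(M)\neq0$, then $\ee$ vanishes at an extreme point.
Lemma~\ref{lem:fixedshift} and Proposition~\ref{prop:fixed} then give (i) and
(ii).

Suppose that $\chi(M)=0$. Let $Z$ realize $(\Sx,\ee)$ as in
Lemma~\ref{lem:reversible}. Take $B\times S^1\subset M$, $L_0$ and $\lambda$
from Proposition~\ref{prop:round}, and apply Proposition~\ref{prop:plug} in
this solid torus.

Fix $c\in K_0$. Choose a ray in $B\setminus\{c\}$ that passes through all
critical points of $\lambda$ other than $c$ and tends to $c$.
Lemma~\ref{lem:ray} gives an open embedding $J$ of $B\setminus\{c\}$ into
itself whose image contains no critical point of $\lambda$. It is the identity
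outside a compact subset of $B$. Define $L$ on $M\setminus E$ by
\[
 L=\lambda\circ J\circ\Pi\quad\text{on }(B\times S^1)\setminus E,
 \qquad L=L_0\quad\text{elsewhere}.
\]
The two formulas agree outside a compact subset of $B\times S^1$, so $L$ is
smooth. It has no critical points, because $\Pi$ is a submersion.

Multiply $W$ by a cutoff that is compactly supported in $B\times S^1$ and
equals $1$ near $E$, and extend the product by zero to $M$. We still call it
$W$. It satisfies $dL(W)=0$ on $M\setminus E$. Take $V$ from
Lemma~\ref{lem:lyapunov}(i) for $L$ and $E$.

The flow of $W+V$ agrees with that of $W$ on $E$, and it strictly increases $L$
on $M\setminus E$. Apply Lemma~\ref{lem:lyapunov}(ii) to $M\setminus E$ and, by
Proposition~\ref{prop:plug}(iv), to $E\setminus\widehat K$. It follows that
$\widehat K$ carries all invariant probabilities. The flow therefore realizes
$(\Sx,\ee)$. It has no singular point or closed orbit, since $Z$ has no
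periodic point.

For the diffeomorphism, let $K\subset\widehat K$ be the base of the suspension.
It is a Cantor set on which $\varphi_W^1$ is conjugate to $\sigma|_Z$. Choose a
smooth function $\kappa\geq0$ on $M$ with zero set $K$, and put
\[
 f=\varphi_{V+\kappa W}^1\circ\varphi_W^1\in\Diff(M).
\]
The sets $M\setminus E$, $E\setminus\widehat K$, $\widehat K\setminus K$ and
$K$ are invariant under $f$. We treat them in turn.

On $M\setminus E$, the map $f$ strictly increases $L$. On
$E\setminus\widehat K$, it moves each point forward along its $W$-orbit, so it
strictly increases the function in Proposition~\ref{prop:plug}(iv). On
$\widehat K\setminus K$, consider the height $t\in(0,1)$ in the suspension. It
is preserved by $\varphi_W^1$. It is strictly increased by the flow of
$\kappa W$, whose orbits there never reach $K$.

By Lemma~\ref{lem:lyapunov}(ii), every $f$-invariant probability is carried by
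$K$. On $K$ we have $f=\varphi_W^1$. Thus $K$ is minimal and $f$ realizes
$(\Sx,\ee)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spectra}]
If $\chi(M)\neq0$, then every $f\in\Diff(M)$ has a fixed point, so
$0\in\He(f)$. For the converse, follow \cite{LT}: let $\Sx$ be the simplex of
Borel probabilities on $A$, and let $\ee$ be the mean. The extreme points are
the Dirac masses, and $\ee$ maps them onto $A$. Apply Theorem~\ref{thm:main}.
The last assertion is the case $A=\{H\}$, together with the variational
principle.
\end{proof}

\end{document}
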